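\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sC}{\mathscr{C}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Area}{Area}

\title{Uniqueness of tangent cones with rigid singular rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a multiplicity one tangent cone of a minimal submanifold is unique if its link has isolated singularities, provided that the cones at these singularities, and the cones that can bubble off from them, belong to a finite list of regular, stable, infinitesimally rigid cones. Nothing is assumed about the Jacobi fields of the link itself, and the codimension is arbitrary. In particular, uniqueness of tangent cones for all area-minimizing hypersurfaces in $\R^9$ follows from the rigidity of the area-minimizing cones in $\R^8$, without classifying them. The main step is a \L{}ojasiewicz-Simon inequality that remains valid as the link degenerates into a bubble tree.
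\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The dilations $\lambda M$ of a minimal submanifold through the origin accumulate, as $\lambda\to\infty$, on a set of minimal cones. The uniqueness problem for tangent cones asks whether this set is a single point. Allard-Almgren~\cite{AA81} proved that it is when one tangent cone has multiplicity one and a smooth integrable link, and Simon~\cite{Sim83} removed the integrability by means of his \L{}ojasiewicz inequality. This settles the problem for area-minimizing hypersurfaces in $\R^8$. In $\R^9$ the link can have isolated singular points, each modeled on an area-minimizing cone in $\R^8$, and the problem is open.

The closest earlier results concern cylinders. Simon~\cite{Sim94} treated cylinders $\bC\times\R$ whose degree one Jacobi fields all come from rotations. This fails for the Simons cone $\bC = C(S^3\times S^3)$, for which uniqueness of $\bC\times \R$ was proved by Sz\'ekelyhidi~\cite{Sz20}. Firester-Tsiamis-Wang~\cite{FTW} added $C(S^2\times S^4)\times\R$. Recently Lihn~\cite{Lihn} replaced $\R$ by $\R^k$ for the Simons cone, and Huang-Zhao~\cite{HZ} did so for both cones, in any codimension. These four papers use the explicit list of Jacobi fields on the cylinder, and the non-vanishing of a particular coefficient in the expansion of the Hardt-Simon leaves. In this paper we allow the link to be arbitrary, and we do not need to know which cones occur at its singular points.

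We call a minimal cone \emph{regular} if it has multiplicity one and a smooth embedded link $\Gamma$. It is \emph{rigid} if in addition every Jacobi field on $\Gamma$ is generated by a rotation. Our main result for hypersurfaces is the following.

\begin{thm}\label{thm:R9}
Let $M$ be an area-minimizing hypersurface in a neighborhood of $0\in\R^9$, let $V$ be a tangent cone at $0$, and let $\theta$ be the largest density of $V$ away from the origin. If every area-minimizing hypercone in $\R^8$ of density at most $\theta$ is rigid, then $V$ is the unique tangent cone at $0$.

The same conclusion holds if $M$ is a stable minimal hypersurface with $\cH^6(\operatorname{sing}M)=0$, if $V$ has multiplicity one, and if every regular stable hypercone in $\R^8$ of density at most $\theta$ is rigid.
\end{thm}

The cones in $\R^8$ need not be strictly stable or strictly minimizing, and the minimal hypersurfaces asymptotic to them may be degenerate and singular. Theorem~\ref{thm:R9} is a case of a result in all dimensions. Let $n\geq 3$, and let $\cM$ be a class of stationary integral $(n+1)$-varifolds in open subsets of $\R^{\ell+1}$ that is closed under restriction, rigid motions, dilations and varifold limits.

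\begin{definition}\label{defn:adm}
A set $\sC$ of non-flat $n$-dimensional cones in $\R^\ell$, consisting of finitely many congruence classes, is \emph{admissible} for $\cM$ if the following hold.
\begin{itemize}
\item[(a)] Each cone in $\sC$ is regular, stable and rigid.
\item[(b)] If $Z\times\R\in\cM$ and a tangent cone of $Z$ at infinity is in $\sC$, then at each point of $Z$ some tangent cone is a multiplicity one plane or belongs to $\sC$.
\end{itemize}
A cone $V\in\cM$ has \emph{singular rays in $\sC$} if at each of its points other than $0$ some tangent cone is a multiplicity one plane, or is congruent to $\bC\times\R$ with $\bC\in\sC$.
\end{definition}

\begin{thm}\label{thm:main}
Let $\sC$ be admissible for $\cM$, and let $V$ have singular rays in $\sC$. If $V$ is a tangent cone of $M\in\cM$ at $0$, or at infinity, then it is the unique one.
\end{thm}

In the following two cases admissibility can be checked from known results. The first contains the theorems of \cite{Sz20,FTW}. In the second, cylinders were treated by Collins-Li~\cite{CL}.

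\begin{cor}\label{cor:examples}
Theorem~\ref{thm:main} applies
\begin{itemize}
\item[(i)] to all stationary integral varifolds, in any codimension, with $\sC$ the area-minimizing cones $C(S^p\times S^q)$, $p+q=n-1$;
\item[(ii)] to special Lagrangian cycles in $\mathbb{C}^4$, with $\sC$ the congruence class of the Harvey-Lawson cone $\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\geq 0\}$.
\end{itemize}
\end{cor}

The lack of a \L{}ojasiewicz-Simon inequality at singular links is pointed out in \cite{Sz20}, and we obtain Theorem~\ref{thm:main} by proving one. Write $\log_q$ for the $q$-fold iterated logarithm. For small $v>0$ let
\[ \omega_q(v) = v\,\log\tfrac1v\,\cdots\,\log_{q-1}\tfrac1v\,\big(\log_q\tfrac1v\big)^2, \qquad \omega_q(0)=0, \]
so that $\int_0^v dv'/\omega_q(v') = 1/\log_q(1/v)$. For $M$ defined in $B_4$ we set
\[ e(M)=\mu_M(B_1)-\mu_V(B_1),\qquad \epsilon(M)^2=\int_{B_2\setminus B_{1/2}}|z^\perp|^2\,d\mu_M. \]

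\begin{thm}\label{thm:Loj}
For $V$ as in Theorem~\ref{thm:main} there is an integer $q$ such that
\[ \omega_q(|e(M)|)\leq\epsilon(M) \]
for all $M\in\cM$ sufficiently close to $V$ as varifolds in $B_4$. In particular all cones in $\cM$ near $V$ have the same density.
\end{thm}

The strategy is a finite dimensional reduction, as in \cite{Sim83}. A spherical slice of $M$ is almost minimal down to a scale that is a power of $\epsilon(M)$. Above this scale it forms a tree of bubbles joined by long conical necks, much as in Edelen's cone decomposition~\cite{Ede}. We correct it to a member of a finite dimensional family, whose parameters include the lengths $T_i$ of the necks. The area on this family is not analytic at $T_i=\infty$. It has only an asymptotic expansion in terms $T_i^je^{-\alpha T_i}$, and as observed in \cite[Remark 3.2]{Sz20}, the danger is an obstruction which vanishes to infinite order without being zero.

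We rule this out by solving the minimal surface equation on necks of \emph{complex} length. The expansions then hold in nearly a half plane, and the Phragm\'en-Lindel\"of principle applies. This is the mechanism that Ilyashenko~\cite{Ily} used for hyperbolic polycycles of planar vector fields. Kaiser-Rolin-Speissegger~\cite{KRS} showed that such expansions generate an o-minimal structure when no powers of $T_i$ occur, and in an o-minimal structure one has Kurdyka's gradient inequality~\cite{Kur}. We cannot exclude these powers, so we prove the gradient inequality directly.

We do not obtain unconditional uniqueness in $\R^9$. The two known non-flat area-minimizing hypercones in $\R^8$ are rigid, but we cannot show that all are, and we use rigidity to keep the exponents $\alpha$ fixed along a neck. We also do not know an area-minimizing cone in $\R^9$ with singular link that is not a cylinder; the point of Theorem~\ref{thm:R9} is that such cones need not be classified. Links with non-isolated singularities, as in \cite{HZ,Lihn}, are not covered.

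In Section~\ref{sec:Dulac} we prove the finite dimensional inequality. In Section~\ref{sec:necks} we study a single neck, and in Section~\ref{sec:tree} we construct and correct the bubble tree. Theorems~\ref{thm:Loj} and \ref{thm:main} are proved in Section~\ref{sec:main}. Finally in Section~\ref{sec:adm} we deduce Theorem~\ref{thm:R9} and Corollary~\ref{cor:examples}.

\subsection{Notation and conventions}
\begin{itemize}
\item An area-minimizing hypersurface is an oriented boundary of least area.
\item $z$ is the position vector in $\R^{\ell+1}$, $z^\perp$ is its component normal to $M$, and $\mu_M$ is the weight measure of $M$. The link of $V$ is $\Sigma\subset S^\ell$.
\item $L_\Gamma$ is the Jacobi operator of $\Gamma\subset S^{\ell-1}$. The cone over $\Gamma$ is stable exactly when $-L_\Gamma\geq -n^2/4$.
\item For small $v$ the function $\omega_q$ is increasing, $\omega_q(2v)\leq3\omega_q(v)$, and $\omega_{q+1}=o(\omega_q)$. Also $\omega_q(v)=o(v^\gamma)$ for every $\gamma<1$.
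\end{itemize}

\section{A gradient inequality for Dulac functions}\label{sec:Dulac}
For $\Lambda>0$ let $\Omega_\Lambda=\{T\in\mathbb{C}:\Re T>\Lambda|T|^{1/2}\}$.

\begin{definition}
A function $f(T)$ of large real $T$, with values in a real Banach space, is a \emph{Dulac function} if it extends holomorphically to some $\Omega_\Lambda$ and has the following property. For every $A$ there is a finite sum $\sum T^je^{-\alpha T}f_{\alpha,j}$, with $\alpha>0$ and integers $j\geq0$, which differs from $f$ by $O(e^{-A\Re T})$ on some $\Omega_{\Lambda(A)}$. We set $f(\infty)=0$.
\end{definition}

We consider functions of $x\in\R^d$ and $T=(T_1,\dots,T_N)$ of the form
\begin{equation}\label{eq:F}
F(x,T)=G\big(x,f_1(T_1),\dots,f_N(T_N)\big),
\end{equation}
where $G$ is real analytic and the $f_i$ are Dulac functions. We write $\nabla F$ for the gradient in the coordinates $y=(x,1/T_1,\dots,1/T_N)$. By Cauchy's estimate $(f_i,T^2f_i')$ is a Dulac function, so the components of $\nabla F$ again have the form \eqref{eq:F}. The goal of this section is the following.

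\begin{thm}\label{thm:Dulac}
If $G$ is analytic near the origin and $G(0)=0$, then there is a $q$ such that $\omega_q(|F|)\leq|\nabla F|$ for all sufficiently small $y$.
\end{thm}

We will place any sequence of points in a connected family of curves along which $F$ behaves like a function of one variable. The one variable fields are variants of the Ilyashenko algebras of Speissegger~\cite{Spe}. The use of Weierstrass preparation to reduce to polynomial inequalities follows Denef-van den Dries~\cite{DD}.

\subsection{Hardy fields}
A Hardy field will mean a field of germs at $+\infty$ of real analytic functions of $s$, containing $\R(s)$ and closed under differentiation. Its elements are eventually monotone, l'H\^opital's rule applies to them, and adjoining a logarithm gives another Hardy field; see \cite{Ros}.

If $\zeta\in\cH$ tends to $+\infty$, we can use it as the independent variable. We call $\cH$ \emph{$\zeta$-regular} if each $g\in\cH$ extends holomorphically to a half plane $\Re\zeta>R$, and if $g\to0$ on the real axis implies $g\to0$ as $\Re\zeta\to\infty$. All asymptotic comparisons in $\cH$ then persist on half planes.

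\begin{lemma}\label{lem:half}
Let $\cH$ be $\zeta$-regular, and let $g\in\cH$ tend to $+\infty$.
\begin{itemize}
\item[(a)] If $g/\zeta\to0$, then $\Re g\geq|g|^{9/10}$ for large $\Re\zeta$.
\item[(b)] If $g/\zeta\to\infty$, then $\cH$ is $g$-regular.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $h\in\cH$ satisfies $0<h<1$ and $\int^\infty h\,d\zeta/\zeta=\infty$. Then $\zeta h'/h\to0$ on the real axis, and hence on half planes. Integrating along circular arcs gives
\begin{equation}\label{eq:slow}
h(\zeta)\sim h(|\zeta|)=|\zeta|^{o(1)}\quad\text{as }\Re\zeta\to\infty.
\end{equation}

For (a) take $h=1-\zeta g'/g$. On the arc from $|\zeta|$ to $\zeta$ we have $d\arg g/d\arg\zeta=\Re(1-h)$. Thus $|\arg g|\leq\frac\pi2(1-\frac12h(|\zeta|))$, and so $\Re g\geq c|g|h(|\zeta|)$. Either $h$ is bounded below, or $|g|=|\zeta|^{1+o(1)}$, and (a) follows in both cases.

For (b) take $h=1-g/(\zeta g')$. We have $\int^\infty h\,d\log g=\infty$, and $d\log g\sim d\log\zeta$ if $h\to0$, so \eqref{eq:slow} applies. Solve $d\log\zeta/d\theta=i(1-h(\zeta))$ for $|\theta|\leq\pi/2$, starting from a large real $\zeta_0$. As long as $\Re\zeta$ is large we have $|\zeta|\asymp\zeta_0$ and $|\arg\zeta|\leq\frac\pi2(1-\frac12h(\zeta_0))$, so that $\Re\zeta\geq\zeta_0^{1-o(1)}$. The solution therefore exists on the whole interval, and along it $g=g(\zeta_0)e^{i\theta}$. This defines a continuous right inverse of $g$ on a half plane, along which $\Re\zeta\to\infty$. It is holomorphic since $g'\neq0$.
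\end{proof}

We define a \emph{tower} of fields as follows. Let $\cH_0$ be the real algebraic functions of $s$, and put $X_0=E_0=\zeta_0=s$. Given $X_k\in\cH_{k-1}$ with $X_k/X_{k-1}\to+\infty$, put
\[ E_k=e^{X_k},\qquad \zeta_k=X_k-(X_k^2X_{k-1})^{1/3}. \]
Let $\cH_k$ consist of the germs which extend holomorphically to a half plane in $\zeta_k$, and which for every $A$ have the form
\[ \sum g_\alpha e^{-\alpha X_k}+O(|e^{-AX_k}|)\quad\text{as }\Re\zeta_k\to\infty, \]
where the sum is finite, $\alpha\in\R$, and $g_\alpha\in\cH_{k-1}$.

\begin{lemma}\label{lem:tower}
$\cH_k$ is a real closed, $\zeta_k$-regular Hardy field. Its elements are bounded by powers of $E_k$, and an element with zero expansion is zero. Moreover, as $\Re\zeta_k\to\infty$,
\begin{equation}\label{eq:domain}
\log|E_{k-1}|=o(\Re X_k),\qquad \Re T\geq|T|^{3/5},
\end{equation}
whenever $T\in\cH_{k-1}$ tends to $+\infty$ and $T=cX_k+O(X_{k-1})$ with $c\geq0$.
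\end{lemma}
\begin{proof}
By induction and Lemma~\ref{lem:half}(b), $\cH_{k-1}$ is $\zeta_k$-regular. If $c=0$, the estimate for $T$ is Lemma~\ref{lem:half}(a). If $c>0$ we apply that result to $T-c\zeta_k\sim c(X_k^2X_{k-1})^{1/3}$, which dominates $T^{2/3}$. Taking $T=X_k-CX_{k-1}$ for every $C$ gives the first estimate in \eqref{eq:domain}.

A bounded holomorphic function on a half plane which decays faster than every exponential on the real axis is zero, by Phragm\'en-Lindel\"of. So a non-zero $g\in\cH_k$ has a leading term, and by \eqref{eq:domain} we have $g=g_\alpha e^{-\alpha X_k}(1+O(|e^{-cX_k}|))$ for some $c>0$. It follows that $\cH_k$ is a $\zeta_k$-regular field. Cauchy's estimate shows that it is closed under differentiation.

The leading exponent is a valuation, with value group $\R$ and real closed residue field $\cH_{k-1}$. Newton's iteration from a simple root modulo the maximal ideal converges on a half plane, and its $j$th iterate has error $O(|e^{-c2^jX_k}|)$. Its limit thus lies in $\cH_k$. So $\cH_k$ is henselian, and hence real closed.
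\end{proof}

\subsection{Frames}
Fix a non-principal ultrafilter on $\mathbf{N}$. For the rest of this section, points and numbers may be sequences $w=(w_\nu)$. Relations and limits are taken along the ultrafilter, and $a\ll b$ means $a/b\to0$. Functions do not depend on $\nu$. A \emph{germ at $w$} is a real analytic function on an open set containing almost all $w_\nu$, two germs being equal if they agree near almost all $w_\nu$.

\begin{definition}
A \emph{frame of level $k$} consists of a point $w$ whose first coordinate $s$ tends to infinity, germs $X_1,\dots,X_k$ at $w$, a real closed field $K$ of germs containing $\R(s)$ and all real powers of $E_j=e^{X_j}$ for $1\leq j\leq k$, and a family of regions. As before $X_0=E_0=s$.

A \emph{region} is a filter on the space of $w$, along which $s\to\infty$, together with a set of \emph{test curves} converging to this filter. A test curve is an analytic germ $\gamma(s)$ with first coordinate $s$, such that the $X_j\circ\gamma$ define a tower $\cH_j(\gamma)$. A statement holds \emph{on} a region if it holds on some set of the filter. A function $g$ is \emph{tame} on a region if it is analytic and bounded by a power of $E_k$ there, its germ is in $K$, and $g\circ\gamma\in\cH_k(\gamma)$ for all the test curves. We require:
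\begin{itemize}
\item[(F1)] Each region has a base of connected open sets containing almost all $w_\nu$. An analytic function on such a set which vanishes along the tails of all the test curves is zero.
\item[(F2)] Any two regions have a common refinement, with a finer filter and fewer curves. Each element of $K$ is tame on some region.
\end{itemize}
\end{definition}

Applying (F2) to $g$ and $1/g$, we see that a non-zero $g\in K$ has constant sign, and is bounded below in absolute value by a power of $E_k^{-1}$, on some region. So an equation or strict inequality between elements of $K$ that holds at $w$ also holds on a region. Any $w=s\to\infty$ gives a frame of level $0$, with $K=\cH_0$ and a single test curve.

Suppose now that we have a frame of level $k-1$ and a germ $X$. Suppose that on some region $X/X_{k-1}\to\infty$, and that $X\circ\gamma\in\cH_{k-1}(\gamma)$ for its test curves. We keep only the refinements of this region. Setting $X_k=X$ extends the tower along each test curve. Write $t=e^{-X}$ and $E=E_{k-1}$.

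For a region $\cU$, let $R_d(\cU)$ be the ring of real analytic functions $g(w,b)$, $b\in\R^d$, with the following property. For every $A$ there is a finite sum $\sum t^\alpha g_\alpha(w,b)$, where $\alpha\in\R$ and the $g_\alpha$ are polynomials in $b$ with coefficients tame on $\cU$, such that for every $N$
\begin{equation}\label{eq:Rd}
g=\sum t^\alpha g_\alpha+O(|t|^A)\quad\text{for complex }|b|<|E|^N.
\end{equation}
We require this on $\cU$, with $g$ holomorphic in $b$. We also require it along each test curve for large $\Re\zeta_k$, with $g$ holomorphic in $(\zeta_k,b)$. Let $R_d$ be the direct limit of these rings over all regions.

\begin{lemma}\label{lem:Weier}
Let $0\neq g\in R_d$. After a real linear change of $b$ we have $g=c\,t^\alpha u\,p$, where $0\neq c\in K$, $u\to1$ uniformly for $|b|<E^N$, and $p\in R_{d-1}[b_d]$ is monic. For $d=0$ this holds with $p=1$. Moreover each $h\in R_d$ is the sum of an element of $R_{d-1}[b_d]$ and a holomorphic multiple of $p$.
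\end{lemma}
\begin{proof}
Suppose that all coefficients of $g\in R_d(\cU)$ have zero germ. By connectedness they vanish on $\cU$. For each fixed real $b$, Lemma~\ref{lem:tower} shows that $g(\cdot,b)$ vanishes on all test curves, and so $g=0$ by (F1).

Thus $g$ has a leading coefficient. After a linear change, and division by $c\,t^\alpha$, we have $g=g_0+O(|t|^\delta)$ for some $\delta>0$, with $g_0$ monic in $b_d$. Write $b=(b',b_d)$, and let $|b'|<|E|^N$. For large $N'$ the circle $|b_d|=|E|^{N'}$ encloses the zeros of $g_0$, and on it $|g_0|\geq1$. The integrals $\frac1{2\pi i}\oint b_d^j\,\partial_{b_d}g/g$ are the power sums of the zeros of $g$ inside this circle, and they define $p$. The remainder of $h$ is
\[ \frac1{2\pi i}\oint\frac{h(\beta)}{p(\beta)}\,\frac{p(\beta)-p(b_d)}{\beta-b_d}\,d\beta. \]
Expand these integrands in powers of $t$. Each coefficient is a polynomial divided by a power of $g_0$, so its integral, a residue at infinity, is a polynomial with tame coefficients. This proves \eqref{eq:Rd} for $p$ and for the remainder, both on the region and along the test curves. Finally $g/p\to1$ on the circle, and hence inside it.
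\end{proof}

We call a number \emph{flat} if it is $O(t(w)^A)$ for every $A$. A frame lies \emph{over} the given one if its point $w'$ extends $w$ by further coordinates, its field contains $K$, and each old region receives the projection of some new region and of its test curves.

\begin{prop}\label{prop:step}
Let $b\in\R^d$ be a bounded point. There is a frame $(w',K')$ of level $k$ over the given one, with $X_k=X$, and there is $\beta\in(K')^d$, such that $\beta(w')-b$ is flat. Moreover, for each old region $\cU$ there is one new region on which $g(w,\beta)$ is tame for all $g\in R_d(\cU)$.
\end{prop}
\begin{proof}
For the last claim it is enough to show that $g(w,\beta)\in K'$. Indeed, we can then take a region over $\cU$ on which $\beta$ is tame and bounded, and substitute $\beta$ into \eqref{eq:Rd}. We use induction on $d$.

\smallskip
\noindent\emph{Case 1: some non-zero $g\in R_d$ is flat at $(w,b)$.} Then the polynomial $p$ of Lemma~\ref{lem:Weier} is flat there, and in particular $d\geq1$. Apply the induction hypothesis to $b'$, obtaining $K'$ and $\beta'$. By Cauchy's estimate the monic polynomial $p(w,\beta',\cdot)\in K'[b_d]$ is flat at $b_d$. So one of its roots $\beta_d\in K'[i]$ differs from $b_d$ by a flat number. The imaginary part of $\beta_d$ is a flat element of $K'$, so it is zero. Dividing by $p$ shows that $h(w,\beta',\beta_d)\in K'$ for all $h\in R_d$.

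\smallskip
\noindent\emph{Case 2: no non-zero $g\in R_d$ is flat at $(w,b)$.} Let $w'=(w,b)$, let $\beta$ be the new coordinates, and fix a constant $\Lambda>|b|$. For $0\neq g\in R_d(\cU)$ let $\cU_g$ be the filter generated by the connected components containing $w'$ of the sets
\[ \{(w,b): w\in U,\ |b|<\Lambda,\ g(w,b)\neq0\},\qquad U\in\cU. \]
Its test curves are all the curves $(\gamma,\tilde\beta)$ converging to it, where $\gamma$ is a test curve of $\cU$ and $\tilde\beta\in\cH_k(\gamma)^d$.

We must show that almost all $w'_\nu$ do lie in one component, and that (F1) holds. For $d=0$ this is clear, since $g$ has no zeros on a refinement of $\cU$. For $d\geq1$ apply Lemma~\ref{lem:Weier} to $(\Lambda^2-\sum b_i^2)g$. The hypothesis of Case 2 also holds for $b'$, so by induction $(w,b')$ is the point of a frame. Over its field $p$ splits into linear factors and positive quadratic factors. The number $b_d$ is not a root, and because of the factor $\Lambda^2-\sum b_i^2$ it lies between two consecutive real roots $\beta_-<\beta_+$. Over a sufficiently small base set, the band $\{\beta_-<b_d<\beta_+\}$ is connected, contains almost all $w'_\nu$, and lies in the set displayed above. It is swept out by the graphs of $(1-\theta)\beta_-+\theta\beta_+$, $0<\theta<1$, and these lift test curves to test curves. So an analytic function vanishing on the test curves vanishes on the band, and hence on the component.

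Let $K'$ consist of the germs at $w'$ which are roots of polynomials over $R_d$ with non-zero discriminant and leading coefficient. By the implicit function theorem this is the real closure of the fraction field of $R_d$, ordered by the values at $w'$. Such a root is analytic on $\cU_g$ if $g$ is divisible by the discriminant and by the leading coefficient $g_1$. As $g_1$ is not flat, $g_1^2>t^{2N}$ at $w'$ for some $N$. If $g$ also contains the factor $g_1^2-t^{2N}$, then the root is bounded by a power of $E_k$. Along a test curve it lies in the real closed field $\cH_k(\gamma)$. Finally, products of the functions $g$ give common refinements. This proves (F2).
\end{proof}

\subsection{Parametrizing a sequence}
\begin{prop}\label{prop:unif}
Let $P=(x,T)$ be a point with $x\to x_\infty$ and $T_i\to\infty$. Let $\cD$ be the ring of all functions \eqref{eq:F} with $G$ analytic near $(x_\infty,0)$. There is a frame, and a map $\Phi$ with components in $K$, such that $\Phi(w)=P$ and $F\circ\Phi\in K$ for all $F\in\cD$. Moreover $|x-x_\infty|+\sum1/T_i<1/s$ at $w$.
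\end{prop}
\begin{proof}
The real span of the $T_i$, modulo bounded numbers, has a basis $1\ll Y_1\ll\dots\ll Y_r$. Including the bounded differences $T_i-\sum_j c_{ij}Y_j$ among the coordinates $x$, we regard $P$ as a function of the bounded point $Q=(x,1/Y_1,\dots,1/Y_r)$, whose limit we call $Q_\infty$. Choose $s\to\infty$ so slowly that $|Q-Q_\infty|\leq e^{-s^2}$ and $Y_{j+1}>s^2Y_j$.

Let $\cD_j$ be the ring generated by $Y_i^{\pm1}$ and $e^{\alpha Y_i}$, for $i\leq j$ and $\alpha\in\R$, and by the functions in $\cD$ involving only those $T_i$ that do not contain $Y_{j+1},\dots,Y_r$. It is closed under differentiation in $Q$.

We construct a finite sequence of approximations to $Q$. Each consists of a frame of some level $k$, an index $j$, and a map $\Phi=(\tilde x,1/\tilde Y_1,\dots,1/\tilde Y_r)$ with components in $K$. We write $\tilde Y_i=\infty$ if the corresponding component is zero. With $\Delta=Q-\Phi(w)$, measured in the maximum norm, we require:
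\begin{enumerate}
\item $-\log|\Delta|\gg X_k$;
\item all $F\circ\Phi$ with $F\in\cD_j$ are tame on one region;
\item if $j<r$, then $Y_{j+1}\gg X_k$, and $\tilde Y_{j+1}/X_k\to\infty$ on a region.
\end{enumerate}
By (1), $\tilde Y_i(w)-Y_i\to0$ whenever $\tilde Y_i\neq\infty$. We begin with $k=j=0$ and $\Phi=Q_\infty$. Unless $j=r$ and $\Delta=0$, we are in one of the following cases.

\begin{itemize}
\item[(I)] We have $j<r$ and $|\Delta|\leq e^{-2cY_{j+1}}$ for a constant $c>0$. Then $\tilde Y_{j+1}\neq\infty$. We set $X=\tilde Y_{j+1}$ and $j'=j+1$.
\item[(II)] We have $\Delta\neq0$, and $-\log|\Delta|\ll Y_{j+1}$ if $j<r$. We set $c=1$ and $j'=j$, and add to $w$ a new coordinate $X$ with the value $-\log|\Delta|$. Let $Z=\tilde Y_{j+1}$, with $Z=\infty$ if $j=r$. We keep $K$, and replace each region by the filter generated by the sets
\[ \{w\in U,\ CX_k<X<Z/C\},\qquad C>1. \]
These are connected for small base sets $U$, by (3). As test curves we take the lifts $X=\theta(ZX_k)^{1/2}$, or $X=\theta sX_k$ if $Z=\infty$, for all $\theta>0$. These graphs sweep out an open set, so we again have a frame of level $k$.
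\end{itemize}

In both cases $X$ can serve as $X_{k+1}$. Put $t=e^{-X}$. We claim that there is one region $\cU$ with
\begin{equation}\label{eq:compose}
F(\Phi+t^cb)\in R_{\dim Q}(\cU)\quad\text{for all }F\in\cD_{j'}.
\end{equation}
Choose $\cU$ so that (2) holds, $\Phi$ and $\tilde Y_1,\dots,\tilde Y_{j'}$ are tame, and $|\tilde x-x_\infty|<1/s$. We also arrange that $\tilde Y_1>s$ and $\tilde Y_{i+1}>s\tilde Y_i$ for $i<j'$. For $i\leq j$ the function $e^{\tilde Y_i}$ is tame, so $\tilde Y_i=O(X_k)$. Hence each $T_i$ occurring in $\cD_{j'}$ takes at $\Phi$ a value $c_iX+O(X_k)$ that tends to infinity. By \eqref{eq:domain}, along the half plane of a test curve the unit disc around this value eventually lies in every $\Omega_\Lambda$.

It follows that each $F\in\cD_j$ is holomorphic, and bounded by a power of $|E_k|$, within a distance $|E_k|^{-N}$ of $\Phi$. This holds on $\cU$ and on the half planes. Taylor's formula and (2) now give \eqref{eq:compose} for such $F$. In case (I), at $\Phi+t^cb$ we have $Y_{j+1}=X/(1+Xt^cb_*)$ for a component $b_*$ of $b$. This gives \eqref{eq:compose} for $Y_{j+1}^{\pm1}$ and $e^{\alpha Y_{j+1}}$. For the remaining generators, insert the expansions of the new functions $f_i(T_i)$ into Taylor's formula for $G$. To any order in $t$ this gives a finite sum of terms $e^{-\alpha Y_{j+1}}Y_{j+1}^lF'$ with $F'\in\cD_j$. The claim follows.

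Now apply Proposition~\ref{prop:step} to the bounded point $b=t^{-c}\Delta$, and replace $\Phi$ by $\Phi+t^c\beta$. Then (1) and (2) hold for $k+1$ and $j'$. To check (3), let $\tilde Y$ be the new approximation to $Y_{j'+1}$, which we may assume is finite. In case (I) we have $\tilde Y>sX$. In case (II) we have $\tilde Y>Z/2$ if $Z\neq\infty$. If $Z=\infty$, then $|\Delta|\geq1/Y_{j+1}$, and so $\tilde Y>e^X/2$. These are inequalities in the new field, so they hold on a region, and each implies (3).

A flat element of $K'$ is zero, so $\beta_i=b_i$ whenever $b_i\in\{0,\pm1\}$. Thus the vanishing components of $\Delta$ remain zero, and each step of type (II) makes another one vanish. There are $r$ steps of type (I). The process therefore stops, with $j=r$ and $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Dulac}]
We work on a small compact box in the coordinates $y$, including the faces $T_i=\infty$. Put $H=|\nabla F|^2$. If the theorem fails, there are $0\neq v_\nu\to0$, and points $P_\nu$ minimizing $H$ on $\{F=v_\nu\}$, such that
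\begin{equation}\label{eq:contra}
H(P_\nu)^{1/2}<\omega_q(|v_\nu|)\quad\text{for all }q\leq\nu.
\end{equation}
We may assume $v_\nu>0$. Restrict $F$ and $H$ to the open face containing almost all $P_\nu$, and count the $T_i$ with finite limits among the variables $x$. Then $dH\wedge dF=0$ at $P$, and the coefficients of this form are in $\cD$. Pull back by the map $\Phi$ of Proposition~\ref{prop:unif}. On some region we then have
\[ dH\wedge dF=0,\qquad F>0,\qquad |y-y_\infty|\leq C/s, \]
and in particular $F\to0$.

Choose a test curve, on a region where $F$, $H$ and $y$ are tame. Along it $F'<0$, so $H=\phi(F)$ for an analytic function $\phi$ on some interval $(0,v_0)$. Since $dH\wedge dF=0$, this identity holds near the curve, and therefore on a connected base set where $F<v_0$. Hence $H(P_\nu)=\phi(v_\nu)$ for almost all $\nu$.

Along the curve l'H\^opital's rule gives $|y'|\leq Cs^{-2}$, so $s^2|F'|\leq C\phi(F)^{1/2}$. On the other hand $F\geq E_k^{-N}$ and $X_i\leq E_{i-1}^N$ for some $N$. So for large $q$ the function $u=1/\log_q(1/F)$ tends to zero more slowly than $1/s$. By l'H\^opital's rule again,
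\[ s^2|F'|/\omega_q(F)=s^2|u'|\to\infty. \]
Thus $\phi(v)^{1/2}/\omega_q(v)\to\infty$ as $v\to0$, contradicting \eqref{eq:contra}.
\end{proof}

\section{Minimal necks}\label{sec:necks}
In this section we fix a regular, stable, rigid cone $\bC\subset\R^\ell$ with link $\Gamma$. We show that a long minimal neck modeled on $\bC$ depends on its length through a Dulac function.

In a stereographic chart of $S^\ell$ the area functional is $\int W\,d\cH^n$, with $W=(1+|x|^2/4)^{-n}$. Under a similarity $x\mapsto p+\lambda Rx$ the weight becomes $W(p)W_\pi$, where
\[ W_\pi=(1+\pi_1\cdot x+\pi_2|x|^2)^{-n}, \]
and $\pi=(\pi_1,\pi_2)=O(\lambda)$ is analytic in $(p,\lambda,R)$. We consider graphs
\[ x=e^{-t}(\vartheta+v(t,\vartheta)),\qquad \vartheta\in\Gamma,\quad 0\leq t\leq T, \]
with $v$ normal to $\Gamma$ in the sphere. Put $\pi(t)=(e^{-t}\pi_1,e^{-2t}\pi_2)$. The Euler-Lagrange equation of $\int W_\pi$ is an autonomous system for $U=(v,v_t,\pi(t))$,
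\begin{equation}\label{eq:ODE}
U'=\mathsf{L}U+\mathcal{N}(U),
\end{equation}
whose linear part is $v_{tt}-nv_t+L_\Gamma v=-n\pi_1(t)^\perp$.

Each eigenvalue $\lambda$ of $-L_\Gamma$ gives two \emph{exponents} $\frac n2\pm(\frac{n^2}4+\lambda)^{1/2}$, which are real by stability. The section $\pi_1^\perp$ is an eigensection, with exponents $1$ and $n-1$. So $\mathsf L$ splits into finite dimensional blocks, and its spectrum consists of $-1$, $-2$ and the exponents. It is diagonalizable, except for Jordan blocks of size two if $n/2$ is an exponent. Let $\Pi^-,\Pi^0,\Pi^+$ be the projections for the negative, zero and positive spectrum. By rigidity, the range of $\Pi^0$ consists of the infinitesimal rotations of $\bC$.

Let $\mathcal B^k$ be the Besov space with norm $\sup_j2^{jk}\Vert\Delta_jv\Vert_{L^2}$, where $\Delta_j$ projects to the eigenvalues of size $4^j$. We use these spaces because they give maximal regularity in the supremum norm in $t$, as in Da Prato-Grisvard~\cite{DG}. Put $\mathcal X^k=\mathcal B^k\times\mathcal B^{k-1}\times\R^{\ell+1}$, and fix integers $k>n+4$ and $l>k+2$. Since $\mathcal B^{k-2}$ is an algebra, $\mathcal N:\mathcal X^k\to\mathcal X^{k-1}$ is holomorphic near $0$, where it vanishes to second order. Let $4c$ be the smallest modulus of a non-zero eigenvalue of $\mathsf L$, and define
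\[ \Vert U\Vert_*=\sup_t e^{c\min\{\Re t,\,\Re(T-t)\}}\Vert U(t)\Vert_{\mathcal X^k}. \]
For $\xi=(\xi^-,\xi^+)$ we impose boundary conditions of the kind introduced by Shilnikov for passages near a saddle:
\begin{equation}\label{eq:BC}
\Pi^-U(0)=\xi^-,\qquad\Pi^+U(T)=\xi^+,\qquad\Pi^0U(T/2)=0.
\end{equation}

\begin{prop}\label{prop:neck}
There are $\epsilon_0,\epsilon_1>0$ such that the following hold.
\begin{itemize}
\item[(i)] For $T\geq1$, any solution of \eqref{eq:ODE}, \eqref{eq:BC} with $\Vert U\Vert_*\leq\epsilon_1$ satisfies $\Vert U\Vert_*\leq C\Vert\xi\Vert$. If $\Vert\xi\Vert<\epsilon_0$, then there is exactly one such solution, and it depends smoothly on $(T,\xi)$.
\item[(ii)] Let $\mathcal S(T,\xi)\in H^l\times H^l\times\R$ consist of the restrictions of $v$ to $2\leq t\leq3$ and to $2\leq T-t\leq3$, and of the weighted area of the part $3\leq t\leq T-3$. Then $\mathcal S(T,\cdot)$ has a limit $\mathcal S(\infty,\cdot)$ in the space of bounded holomorphic maps on $\{\Vert\xi\Vert<\epsilon_0\}$, and $\mathcal S(T,\cdot)-\mathcal S(\infty,\cdot)$ is a Dulac function with values in this space.
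\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1.} Let $T\geq1$ or $T\in\Omega_4$, and put $S=\Re T$. Join $0$ to $T$ by a contour $t(\sigma)$, $0\leq\sigma\leq S$, with $t'=1+i\operatorname{Im}T$ on the middle unit interval and $t'=1$ elsewhere. Along it the problem reads
\begin{equation}\label{eq:Duhamel}
\begin{aligned}
U(t)={}&e^{t\mathsf L}\xi^-+e^{(t-T)\mathsf L}\xi^++\int_0^te^{(t-u)\mathsf L}\Pi^-\mathcal N(U)\,du\\
&+\int_T^te^{(t-u)\mathsf L}\Pi^+\mathcal N(U)\,du+\int_{T/2}^t\Pi^0\mathcal N(U)\,du.
\end{aligned}
\end{equation}
The spectrum is real. So on the range of $\Delta_j$ the kernels in the first two integrals are bounded by $Ce^{-\max\{4c,\,c'2^j\}|\Re(t-u)|}$, with an additional factor $1+|t-u|$ on the Jordan blocks. Integration gains a factor $2^{-j}$, which recovers the derivative lost by $\mathcal N$.

The term $\mathcal N(U)$ decays towards the middle at the rate $2c$, and the homogeneous terms decay at the rate $4c$. So whenever the relevant part of the contour meets the middle interval we have a spare factor $e^{-cS/2}$. This absorbs $|t'|$ and $|t-u|$, both of which are $O(S^2)$. Thus the right side of \eqref{eq:Duhamel} has norm at most $C\Vert\xi\Vert+C\Vert U\Vert_*^2$, and it is a contraction on a small ball, uniformly in $T$. We obtain a solution that is bounded and holomorphic in $\xi$ for $\Vert\xi\Vert<2\epsilon_0$. This proves (i), where the smooth dependence on $T$ follows from the implicit function theorem after rescaling $[0,T]$ to a fixed interval.

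\smallskip
\noindent\emph{Step 2.} Let $U_J$ be the solution obtained when $\xi$ and $\mathcal N$ are projected to the first $J$ blocks. It satisfies the same bounds. By compactness and uniqueness, $U_J\to U$ in $\mathcal X^{k-1}$ along each contour. The Taylor coefficients of $U_J$ in $\xi$ are found recursively from \eqref{eq:Duhamel}. They are finite sums of monomials
\[ t^i\tau^je^{-\alpha t-\beta\tau},\qquad\tau=T-t, \]
independent of the contour. It follows that the corresponding map $\mathcal S_J$ is bounded and holomorphic in $T\in\Omega_4$, with $L^2$ in place of $H^l$. The same then holds for $\mathcal S$.

Let $\mathsf S$ be the discrete semigroup generated by the moduli of the eigenvalues of $\mathsf L$, together with $0$, and let $\kappa=3/(4c)$. We claim that all the monomials satisfy
\begin{equation}\label{eq:degrees}
2\alpha,\,2\beta,\,\alpha+\beta\in\mathsf S,\qquad i\leq2\kappa\alpha,\qquad j\leq2\kappa\beta,
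\end{equation}
and have \emph{slack} $\kappa(\alpha+\beta)-i-j$ at least $2$. This holds for the first two terms of \eqref{eq:Duhamel}. A product of two or more such monomials satisfies \eqref{eq:degrees} with slack at least $4$. Each integral in \eqref{eq:Duhamel} is composed of at most two scalar integrations. So it is enough to check that one scalar integration preserves \eqref{eq:degrees}, and gives terms whose slack has dropped by at most one, or else is at least $3$.

Consider $\int_0^te^{-\mu(t-u)}(\cdot)\,du$ with $\mu>0$. If $\alpha-\beta\neq\mu$, the upper limit gives terms with the same exponents and no higher degrees. The lower limit gives terms $T^{j'}e^{-\mu t-\beta T}$ with $j'\leq j\leq2\kappa\beta$, which satisfy \eqref{eq:degrees} with slack at least $\kappa\mu\geq3$. If $\alpha-\beta=\mu$, the exponents are unchanged, the degree in $\tau$ is at most $j$, and the total degree is at most $i+j+1\leq\kappa(\alpha+\beta)\leq2\kappa\alpha$. The integrals from $T$ are symmetric. For $\int_{T/2}^t$, the terms from the lower limit, and all terms if $\alpha=\beta$, have both exponents equal to $(\alpha+\beta)/2$ and total degree at most $i+j+1$. This proves the claim.

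Consequently each Taylor coefficient of $\mathcal S_J$ is a finite combination of functions $T^je^{-\alpha T}$ with $2\alpha\in\mathsf S$ and $j\leq4\kappa\alpha+1$. For the area we use that its integrand is $e^{-nt}$ times an analytic function of $U$. These bounds are independent of $J$ and of the order of the Taylor coefficient.

\smallskip
\noindent\emph{Step 3.} Given $A$, let $P$ be a product of operators $\partial_T+\alpha$, $\alpha\geq0$, which annihilates all these functions with $\alpha\leq A$. Let $h$ be the part of $\mathcal S_J$ of degree $i$ in $\xi$, where $\Vert\xi\Vert<\epsilon_0$. By Cauchy's estimates $\Vert Ph\Vert\leq C_A2^{-i}$ on $\overline\Omega_5$. The function
\[ e^{A(T-10T^{1/2})}Ph \]
tends to zero at infinity in $\overline\Omega_5$, since the exponents in $Ph$ exceed $A$. On $\partial\Omega_5$ the exponential factor has modulus at most one. The maximum principle gives $\Vert Ph\Vert\leq C_A2^{-i}e^{-A\Re T/2}$ on $\Omega_{20}$. Summing over $i$ and letting $J\to\infty$, we get $P\mathcal S=O(e^{-A\Re T/2})$ in $L^2$.

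On the horizontal parts of the contour, $v$ is a small solution of an elliptic system. By interior estimates $\mathcal S$ is bounded in $H^{2l}$, and so by interpolation $P\mathcal S=O(e^{-A\Re T/4})$ in $H^l$, uniformly in $\xi$. We now invert the factors $\partial_T+\alpha$ one at a time. If $\alpha$ is less than the current rate of decay we integrate horizontally from $+\infty$. Otherwise we integrate from a fixed point, first along the real axis and then vertically. Since $|T|\leq(\Re T)^2$, each step loses arbitrarily little in the rate. Thus $\mathcal S$ is a finite sum of terms $T^je^{-\alpha T}$, up to $O(e^{-A\Re T/5})$. As $\mathcal S$ is bounded, the only term with $\alpha=0$ is constant. Since $A$ was arbitrary, this proves (ii).
\end{proof}

Every neck is of this form after a rotation. This is a version of the decay estimate of Allard-Almgren~\cite{AA81}.

\begin{lemma}\label{lem:twist}
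The following holds for sufficiently small $\epsilon_2>0$. Let $|\pi|<\epsilon_2$, $T\geq1$, and let $S$ be $W_\pi$-minimal. Suppose that for each $t\in[0,T]$, on the annulus $e^{-t-2}<|x|<e^{2-t}$, it is $\epsilon_2$-close to some rotation of $\bC$ in the scale invariant $C^l$ sense. Then a rotation of $S$ is, for $0\leq t\leq T$, one of the solutions in Proposition~\ref{prop:neck}, with $\Vert\xi\Vert\leq C\epsilon_2$.
\end{lemma}
\begin{proof}
Let $1\leq T'\leq T$. By rigidity and the implicit function theorem we can rotate $S$ so that near $t=T'/2$ it is a small graph with $\Pi^0U(T'/2)=0$. The rotation is unique modulo the symmetries of $\bC$, and can be chosen continuously in $T'$.

The set of $T'$ for which the rotated $S$ is a graph over $[0,T']$ with $\Vert U\Vert_*\leq\epsilon_1$ is closed and contains $1$. For such $T'$, the values of $U$ at the two ends are within $C\epsilon_2$ of the data $U_0$ of rotated cones. Since $\mathsf LU_0=-\mathcal N(U_0)$, we have $\Vert\Pi^\pm U_0\Vert\leq C\Vert U_0\Vert^2$. Hence
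\[ \Vert U\Vert_*\leq C\Vert\xi\Vert\leq C\epsilon_2+C\Vert U\Vert_*^2. \]
If $\epsilon_1$ was chosen small, this gives $\Vert U\Vert_*\leq C\epsilon_2<\epsilon_1$. So the set is also open.
\end{proof}

We record a consequence. By Allard's theorem~\cite{All72} and the implicit function theorem, a rigid cone is isolated modulo rotations among stationary integral cones. The set of tangent cones at a point, or at infinity, is connected. So if $\bC$ is one of them, then all are rotations of $\bC$, and Lemma~\ref{lem:twist} with $T\to\infty$ gives smooth convergence to $\bC$ at a polynomial rate. In particular $\Sigma$, and each $Z$ in Definition~\ref{defn:adm}(b), has only finitely many singular points, and has conical ends with polynomial convergence.

\section{Bubble trees}\label{sec:tree}
Let $V$ be as in Theorem~\ref{thm:main}. In this section we fix a sequence $M_\nu\to V$ in $\cM$, and numbers $0<\epsilon_\nu\to0$ with $\epsilon(M_\nu)\leq\epsilon_\nu$. We replace a slice of $M_\nu$ by a submanifold that is minimal modulo a finite dimensional space. We pass to subsequences freely, and usually omit the index $\nu$. Constants may depend on the sequence, but not on $\nu$.

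By the weak type estimate for the maximal function, after dilating $M$ by a factor in $(0.9,1.1)$ we have
\begin{equation}\label{eq:maximal}
\int_{||z|-1|<r}|z^\perp|^2\,d\mu_M\leq C\epsilon^2r\quad\text{for all }r<1/10.
\end{equation}
By the monotonicity formula this changes $e(M)$ by $O(\epsilon^2)$. Let $S=\operatorname{spt}M\cap S^\ell$. We view $S$ and $\Sigma$ in $\R^\ell$, using stereographic projection from a point outside $\Sigma$.

Suppose that $x_\nu\in\R^\ell$ is bounded and $\epsilon^{2/n}\ll r_\nu\ll1$. By \eqref{eq:maximal}, any limit of the blowups of $M$ at $x_\nu$ and scale $r_\nu$ is invariant in the radial direction, so it has the form $Z\times\R\in\cM$. We call $Z$ a \emph{limit at $(x_\nu,r_\nu)$}. By Allard's theorem $r_\nu^{-1}(S-x_\nu)\to Z$ smoothly near the regular multiplicity one points of $Z$.

\subsection{The decomposition}
Fix $m_0\in(n/2,n-1)$, and let $\sigma_0=\epsilon^{1/m_0}\gg\epsilon^{2/n}$.

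\begin{lemma}\label{lem:child}
Let $Z$ be a limit at $(x,\lambda)$, where $\lambda\gg\sigma_0$, which is asymptotic to a cone in $\sC$. Alternatively let $Z=\Sigma$ and $(x,\lambda)=(0,1)$. Let $p$ be a singular point of $Z$, with cone $\bC$ and density $\theta$. There are $x',\lambda'$ with $(x'-x)/\lambda\to p$ and $\sigma_0\leq\lambda'\ll\lambda$ such that:
\begin{itemize}
\item[(i)] if $\lambda'\ll r\ll\lambda$, then every limit at $(x',r)$ is a rotation of $\bC$;
\item[(ii)] if $\lambda'\gg\sigma_0$, then the limit at $(x',\lambda')$ is asymptotic to a rotation of $\bC$, and has density less than $\theta$ at every point.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\delta>0$ so that $[\theta-\delta,\theta)$ contains neither $1$ nor the density of a cone in $\sC$. Let $D$ be a closed ball around $p$ containing no other singular point. Let $\lambda'$ be the least $r\geq\sigma_0$ such that $M$ has density ratio at least $\theta-\delta$ in a closed ball of radius $r$ centered at some $x'\in x+\lambda D$. Then $\lambda'\ll\lambda$, and $(x'-x)/\lambda\to p$ by monotonicity. All limits at $(x',r)$ with $r\ll\lambda$ have density ratios at most $\theta$. If $r\gg\lambda'$, they have density at least $\theta-\delta$ at the origin.

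If $r^+/\lambda\to0$ sufficiently slowly, then (i) holds for $r\gtrsim r^+$. Suppose that (i) fails. Then for all small $\eta>0$ there is a largest $r\leq r^+$ at which the blowup has distance at least $\eta$ from the rotations of $\bC\times\R$, and $\lambda'\ll r\ll r^+$. The tangent cones at infinity of the limit $Z'$ are within $\eta$ of rotations of $\bC$, so they are rotations of $\bC$. By Definition~\ref{defn:adm}(b) and the choice of $\delta$, the density of $Z'$ at the origin is $\theta$. So $Z'$ is a cone, and hence a rotation of $\bC$, which is a contradiction.

The first claim in (ii) follows from (i). A point of density $\theta$ would contradict the minimality of $\lambda'$.
\end{proof}

Starting from $\Sigma$ we apply the lemma at every singular point, and repeat as long as $\lambda'\gg\sigma_0$. The densities decrease strictly, so we obtain a finite tree. Each vertex $a$ has a center $x_a$ and a scale $\lambda_a$, and if $\lambda_a\gg\sigma_0$ it has a limit $Z_a$. It is joined to its parent $a^-$ by the \emph{neck} $\lambda_a\ll|x-x_a|\ll\lambda_{a^-}$.

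We next truncate the tree. Choose $m\in(m_0,n-1)$ so that $m$ is not an exponent of any cone in $\sC$, and $1/m$ is not the limit of any $\log\lambda_a/\log\epsilon$. Each branch which reaches below the scale $\epsilon^{1/m}$ crosses this scale in a neck, and the limit there is a cone $\bC\in\sC$. Put $\sigma=K\epsilon^{1/m}$. Here $K\to\infty$ so slowly that $K\leq|\log\epsilon|$, and that at the scale $\sigma$ each of these necks is within $K^{-m}$ of its cone in $C^{l+3}$.

On each such neck we interpolate to the exact cone between the radii $3\sigma$ and $2\sigma$, and discard everything inside the radius $\sigma$. We regard the result as a vertex with $\lambda_a=\sigma$ and $Z_a=\bC\setminus B_1$, and call it a \emph{stump}. We obtain a smooth compact submanifold $\tilde S$, whose boundary lies in the stumps. From now on we use the truncated tree.

Let $\varrho=\min_a(\lambda_a+|x-x_a|)$. By Lemma~\ref{lem:child} and Allard's theorem, $\tilde S$ has bounded geometry at the scale $\varrho$, and so does $M$ near the retained part of $S$. Since $z^\perp$ is a Jacobi field on $M$, \eqref{eq:maximal} gives there
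\begin{equation}\label{eq:zperp}
\varrho^j|\nabla^jz^\perp|\leq C_j\epsilon\varrho^{-n/2}.
\end{equation}
Let $e_0=z^\top/|z^\top|$. The component normal to $M$ of the spherical mean curvature vector of $S$ is $nz^\perp-A_M(e_0,e_0)$, and $A_M(e_0,z^\top)=-\nabla_{e_0}^\perp z^\perp$. The remaining component is determined by orthogonality to $z$. So the mean curvature of $S$ is $O(\epsilon\varrho^{-1-n/2})$, with corresponding bounds for its derivatives. On the stumps the mean curvature of $\tilde S$ is $O(K^{-m}\sigma^{-1})=O(\epsilon\sigma^{-1-m})$.

Write $C^{j,\alpha}_\gamma$ for the scale invariant H\"older space of sections that are $O(\varrho^\gamma)$, and $\mathbf H$ for the mean curvature with respect to the weight $W$. We have shown that
\begin{equation}\label{eq:H}
\Vert\mathbf H(\tilde S)\Vert_{C^{l,\alpha}_{-1-m}}\leq C\epsilon.
\end{equation}

\subsection{Correcting the slice}
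Since $m$ is not an exponent, the Jacobi operator $C^{l+2,\alpha}_{1-m}\to C^{l,\alpha}_{-1-m}$ is invertible on each cone in $\sC$. It is Fredholm on each $Z_a$, with the same power weight at all conical ends and with Dirichlet conditions on the stumps. Its range is the annihilator of finitely many Jacobi fields. For these facts see Lockhart-McOwen~\cite{LM}, and Marshall~\cite{Mar} for H\"older spaces.

We can therefore choose a finite dimensional complement $\mathcal E_a$ to the range, consisting of smooth normal fields supported in the interior of a compact set $D_a\subset\operatorname{reg}Z_a$. For a normal graph over $D_a$, we identify the mean curvature with its projection to the normal bundle of $Z_a$.

\begin{prop}\label{prop:correct}
For large $\nu$ there is a graph $S'$ over $\tilde S$, of size $o(1)$ in $C^{l+2}_1$ and with the same boundary, such that the following hold.
\begin{itemize}
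\item[(i)] Over $D_a$, the weighted mean curvature of $\lambda_a^{-1}(S'-x_a)$ is an element $h_a\in\mathcal E_a$, with $|h_a|\leq C\epsilon\lambda_a^{-m}$. Elsewhere $\mathbf H(S')=0$.
\item[(ii)] The spherical area satisfies $|\Area(S')-(n+1)\mu_M(B_1)|\leq C\sigma^n$.
\end{itemize}
\end{prop}
\begin{proof}
We take graphs of sections $u$ of a bundle that is $o(1)$-close to the normal bundle of $\tilde S$, and that equals the normal bundle of $Z_a$ over $D_a$. Let $L$ be the linearization of $\mathbf H$. We claim that
\[ (u,h)\mapsto Lu-\sum_a\lambda_a^{-1}h_a \]
has a right inverse on $C^{l,\alpha}_{-1-m}$ that is bounded independently of $\nu$. Here $u\in C^{l+2,\alpha}_{1-m}$ vanishes on the boundary, and $h_a\in\mathcal E_a$ has the norm $\lambda_a^m|h_a|$.

Fix a large $J$. Divide each neck into segments of length comparable to $J$ in the variable $\log|x-x_a|$, and attach end segments of length $3J$ to the adjacent vertices. Write a given $f$ as $\sum f_i$ using a corresponding partition of unity. On the $J$-neighborhood of the support of $f_i$, after scaling, $\tilde S$ is within $o(1)+O(e^{-cJ})$ of some $Z_a$ or of a cone in $\sC$. Solve the equation for $f_i$ on this model. Then multiply the solution by a cutoff function that equals one on the support of $f_i$, and whose derivatives in $\log|x-x_a|$ are $O(1/J)$. The supports have bounded overlap, so the sum solves the equation with a relative error $O(1/J)+o(1)$. This proves the claim.

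On the ball of radius $C\epsilon$, the nonlinear terms have Lipschitz constant at most $C\sup\epsilon\varrho^{-m}\leq CK^{-m}\to0$. So by \eqref{eq:H} and the contraction mapping theorem there is a solution $(u,h)$ with norm at most $C\epsilon$. This gives (i).

The area of $\{r\leq\varrho\leq2r\}$ is at most $Cr^n$, and $2m>n$. Therefore
\[ |\Area(S')-\Area(\tilde S)|\leq C\int_{\tilde S}(\epsilon\varrho^{-m})^2\leq C\epsilon^2\sigma^{n-2m}\leq C\sigma^n. \]
Let $\chi$ be a cutoff function on $\R^{\ell+1}$, supported in balls of radius $C\sigma$ around the centers of the stumps, equal to one where $S$ was modified, and with $|\nabla\chi|\leq C/\sigma$. The first variation formula gives
\[ (n+1)\mu_M(B_1)=\int_{B_1}\operatorname{div}_M(\chi z)\,d\mu_M+\int_S(1-\chi)|z^\top|. \]
The first integral is $O(\sigma^n)$ by monotonicity. By \eqref{eq:zperp} the second differs from $\Area(\tilde S)$ by $O(\sigma^n+\epsilon^2|\log\sigma|)=O(\sigma^n)$. This gives (ii).
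\end{proof}

\section{The main argument}\label{sec:main}
We now put the submanifolds $S'$ into one finite dimensional family.

\begin{prop}\label{prop:reduce}
After passing to a subsequence there are a constant $\eta>0$, a function $F$ of the form \eqref{eq:F} with $G(0)=0$, and points $(x_\nu,T_\nu)\to(0,\infty)$, such that
\[ |\nabla F(x_\nu,T_\nu)|\leq C\epsilon_\nu,\qquad|F(x_\nu,T_\nu)-(n+1)e(M_\nu)|\leq\epsilon_\nu^{1+\eta}. \]
\end{prop}
\begin{proof}
\emph{Step 1.} Fix a small $r_0>0$. For each vertex $a$ other than the root, define $p_a$ and $T_a$ by
\begin{equation}\label{eq:place}
x_a=x_{a^-}+\lambda_{a^-}p_a,\qquad\lambda_a=r_0^2e^{-T_a}\lambda_{a^-}.
\end{equation}
Then $p_a$ converges, and $T_a\to\infty$. If $r_0$ is small enough, the part of $S'$ between the radii $r_0\lambda_{a^-}$ and $\lambda_a/r_0$ around $x_a$ is far from the sets $D_b$, and satisfies the hypotheses of Lemma~\ref{lem:twist}. It is therefore given by
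\begin{equation}\label{eq:neckparam}
x_a+r_0\lambda_{a^-}R_a\,e^{-t}(\vartheta+v_a),\qquad0\leq t\leq T_a,
\end{equation}
where $R_a$ is a rotation, and $v_a$ is a solution from Proposition~\ref{prop:neck} with $\Vert\xi_a\Vert\leq\epsilon_0/2$. We may assume that $R_a$ converges.

We call $\{-1\leq t\leq3\}$ and $\{-1\leq T_a-t\leq3\}$ the \emph{collars} of this neck. Their subsets $\{2\leq t\leq3\}$ and $\{2\leq T_a-t\leq3\}$ are the \emph{overlaps}. Let $Z_a^\circ$ be the compact part of $Z_a$ which includes the limits of the adjacent collars and ends with them.

\smallskip
\noindent\emph{Step 2.} We now let $p_a,R_a$ vary near their limits and let the $T_a$ be large, with $x_a,\lambda_a$ defined by \eqref{eq:place}. On $Z_a^\circ$ choose a transverse bundle which is the normal bundle over $D_a$, and is the direction of $v$ on the collars. Let $u_a$ be a small $H^l$ section of it, vanishing on $\partial Z_a$ if $a$ is a stump.

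For each collar $b$ of $Z_a^\circ$, let $\mathsf R_b$ be the rigid motion which, in the chart $x\mapsto x_a+\lambda_ax$, takes the limiting center and rotation of that neck to the current ones. Let $\chi_b$ be a cutoff function on $Z_a^\circ$, equal to one on this collar and supported near it. We deform $Z_a^\circ$ by
\[ y\mapsto\Big(1-\sum_b\chi_b(y)\Big)(y+u_a(y))+\sum_b\chi_b(y)\,\mathsf R_b(y+u_a(y)), \]
and place it using the chart of $a$. Write $\mathbf z=(p_a,R_a,u_a)_a$, which we regard as a point near the origin of a Hilbert space.

The deformed collars are graphs of the form \eqref{eq:neckparam}. Their Cauchy data at $t=0$ and $t=T_a$, and the parameter $\pi$ of the neck, define data $\xi_a$ by the first two equations in \eqref{eq:BC}. Let $v_a$ be the corresponding solution. Interpolating between the collars and $v_a$ on the overlaps gives a submanifold $S(\mathbf z,T)$.

Let $\mathcal A(\mathbf z,T)$ be its spherical area. Let $\Psi(\mathbf z,T)$ consist of
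\begin{itemize}
\item the weighted mean curvatures of the deformed $Z_a^\circ$, in their own charts, projected to the transverse bundles, as elements of $H^{l-2}/\mathcal E_a$;
\item the differences between the collars and the $v_a$ on the overlaps, in $H^l$.
\end{itemize}
Both $\mathcal A$ and $\Psi$ are analytic functions of $\mathbf z$ and of
\[ f_a(T_a)=\big(e^{-T_a},\ \mathcal S(T_a,\cdot)-\mathcal S(\infty,\cdot)\big), \]
and the $f_a$ are Dulac functions by Proposition~\ref{prop:neck}. By Step 1 and Proposition~\ref{prop:correct}(i) we have $S'_\nu=S(\mathbf z_\nu,T_\nu)$, with $\mathbf z_\nu\to0$ and $\Psi(\mathbf z_\nu,T_\nu)=0$. In the limit $\Psi(0,\infty)=0$, and Proposition~\ref{prop:correct}(ii) gives $\mathcal A(0,\infty)=\Area(\Sigma)$.

\smallskip
\noindent\emph{Step 3.} Since $l>k+2$, the derivative of $\xi_a$ in $\mathbf z$ is a compact operator. So up to compact terms, $D=D_{\mathbf z}\Psi(0,\infty)$ sends $\dot u$ to its image under an elliptic operator, together with its restriction to the overlaps. The overlaps cover a neighborhood of the boundary of each $Z_a^\circ$, apart from the Dirichlet boundaries of the stumps. By elliptic estimates, $D$ has finite dimensional kernel and closed range.

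Project the equation $\Psi=0$ to the range of $D$, and apply the analytic implicit function theorem, with the $f_a$ as parameters. We obtain a map $\mathbf z(x,T)$, analytic in $x\in\ker D$ and in the $f_a(T_a)$, whose graph contains all nearby zeros of $\Psi$. In particular $\mathbf z_\nu=\mathbf z(x_\nu,T_\nu)$ with $x_\nu\to0$. Define
\[ F(x,T)=\mathcal A(\mathbf z(x,T),T)-\Area(\Sigma). \]
Since $m<n-1$ and $K\leq|\log\epsilon|$, we have $\sigma^{n-1}=o(\epsilon^{1+\eta})$ for some $\eta\in(0,1)$. The second estimate of the proposition thus follows from Proposition~\ref{prop:correct}(ii).

To estimate $\nabla F$ we use the first variation formula on $S'_\nu$. Only the sets $D_a$ and the boundaries of the stumps contribute. Under $\partial_x$ and $T_b^2\partial_{T_b}$ their points move with bounded speed, because their positions $x_a+\lambda_a(y+u_a)$ are analytic in $x$ and the $f_b(T_b)$. Hence
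\[ |\nabla F(x_\nu,T_\nu)|\leq C\sum_a\lambda_a^{n-1}|h_a|+C\sigma^{n-1}\leq C\epsilon\sum_a\lambda_a^{n-1-m}+C\epsilon\leq C\epsilon. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Loj}]
If the theorem fails, there are $M_\nu\to V$ and $\epsilon_\nu>0$ with $\epsilon(M_\nu)\leq\epsilon_\nu<\omega_\nu(|e_\nu|)$, where $e_\nu=e(M_\nu)$. We can take $M_\nu$ so close to $V$ that $\omega_\nu(|e_\nu|)\leq\nu^{-1}\omega_q(|e_\nu|)$ for all $q<\nu$. By Proposition~\ref{prop:reduce} and Theorem~\ref{thm:Dulac}, there is a fixed $q$ such that along a subsequence
\[ \omega_q(|e_\nu|)\leq C\omega_q(|F(x_\nu,T_\nu)|)+C\omega_q(\epsilon_\nu^{1+\eta})\leq C\epsilon_\nu. \]
This is a contradiction for large $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the origin. The argument at infinity is the same, with $2^{-j}$ in place of $2^j$. Put $e_j=e(2^jM)$ and $\epsilon_j=\epsilon(2^jM)$. The sequence $e_j$ tends monotonically to zero. By the monotonicity formula, the interval $I_j$ between $e_{j-1}$ and $e_{j+1}$ has length comparable to $\epsilon_j^2$.

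Suppose that $2^jM$ is close enough to $V$ for Theorem~\ref{thm:Loj} to apply. For $v\in I_j$ we then have $\omega_q(|v|)\leq\omega_q(|e_j|+C\epsilon_j^2)\leq C\epsilon_j$, and so
\begin{equation}\label{eq:sum}
\epsilon_j\leq C\int_{I_j}\frac{dv}{\omega_q(|v|)}.
\end{equation}
Also, for $\chi\in C^1_c(B_2\setminus\overline B_1)$, stationarity gives $\frac d{d\tau}\mu_{e^\tau M}(\chi)=\int z^\perp\cdot\nabla\chi\,d\mu_{e^\tau M}$. Therefore
\begin{equation}\label{eq:move}
|\mu_{2^{j+1}M}(\chi)-\mu_{2^jM}(\chi)|\leq C_\chi\epsilon_j.
\end{equation}

Choose $j_\nu$ with $2^{j_\nu}M\to V$. If $V$ is not the only tangent cone, there is a first $j'_\nu>j_\nu$ at which $2^jM$ leaves a fixed small neighborhood of $V$. A subsequence of $2^{j'_\nu}M$ converges to a cone $V'\neq V$. Since $1/\omega_q$ is integrable at $0$, \eqref{eq:sum} shows that $\sum_{j_\nu\leq j<j'_\nu}\epsilon_j\to0$. By \eqref{eq:move} the cones $V$ and $V'$ agree on an annulus, so they are equal. This is a contradiction.
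\end{proof}

\section{Admissible sets of cones}\label{sec:adm}

\begin{proof}[Proof of Theorem~\ref{thm:R9}]
Let $\cM$ be the area-minimizing hypersurfaces in $\R^9$, and let $\sC$ be the non-flat area-minimizing hypercones in $\R^8$ of density at most $\theta$. These are regular and stable, and they form a compact set. Each is isolated modulo rotations, so there are finitely many congruence classes. Definition~\ref{defn:adm}(b) holds by monotonicity, and $V$ has singular rays in $\sC$. So Theorem~\ref{thm:main} applies.

In the stable case let $\cM$ consist of the stationary integral varifolds with stable regular part and $\cH^6$-null singular set. We use three results of Schoen-Simon~\cite{SS}. This class is closed under limits; its analogue in $\R^8$ contains only cones with smooth links; and near a regular point of a limit the convergence is by ordered smooth sheets.

Let $\sC$ be the non-flat regular stable hypercones in $\R^8$ of density at most $\theta$. Their links are connected, so a sequence of them converges with only one sheet. Hence $\sC$ is again compact, and so it is finite modulo rotations.

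It remains to exclude tangent cones of higher multiplicity at points of $\Sigma$, and at points of the varifolds $Z$ in Definition~\ref{defn:adm}(b). Sheeting on annuli splits a punctured neighborhood of such a point into ordered sheets, any two of which are equal or disjoint. By Ilmanen's maximum principle~\cite{Ilm}, the supports of two stationary hypersurfaces cannot meet in an isolated point. So the sheets coincide, and a component of the regular set has higher multiplicity. This is impossible for $\Sigma$ by assumption. It is impossible for $Z$ because every component is unbounded, and $Z$ has multiplicity one near infinity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In both cases the first non-zero eigenvalue of $-\Delta_\Gamma$ is $n-1$, and its eigenfunctions are the linear functions. Let $P$ be the linear span of $\bC$. On fields orthogonal to $P$ we have $L_\Gamma=\Delta+n-1$, so it is enough to check stability and rigidity within $P$. Stability holds since the cones are area-minimizing.

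For $C(S^p\times S^q)$ we have $L_\Gamma=\Delta+2(n-1)$ in $P$, and the eigenvalues of $-\Delta$ are
\[ (n-1)\Big(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q\Big). \]
So the kernel is the eigenspace with $i=j=1$, which consists of rotations. On the Harvey-Lawson cone the Jacobi operator is the Hodge Laplacian on one-forms, by McLean~\cite{McL}. The link is a flat torus, whose first eigenvalues $0,2,6$ have multiplicities $1,6,6$. By separation of variables the Jacobi fields of degree one are $r\,dr$, $r^2{*}d\phi$ and $d(r^2\phi')$, where $\phi$ and $\phi'$ have eigenvalues $2$ and $6$. They span a space of dimension $13=\dim SO(6)-2$, so this cone is also rigid.

Now let $Z$ be asymptotic to $\bC$. A linear function vanishing on $P$ is harmonic on $Z$, and is $O(r^{1-c})$ by the polynomial convergence at infinity. The cone has no homogeneous harmonic function with degree in $(0,1)$, so this function tends to a constant at infinity. By the maximum principle it is constant. Thus $Z$ lies in a translate of $P$.

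In case (i) we use Edelen-Spolaor~\cite[Theorem 3.1]{ES}: a stationary integral varifold in the unit ball of $\R^{n+1}$ that is sufficiently close to an area-minimizing quadratic cone is, in $B_{1/2}$, either smooth or has a single singularity modeled on the same cone. Applied to the blowdowns of $Z$, this gives Definition~\ref{defn:adm}(b).

In case (ii) we let $\cM$ be the images of special Lagrangian cycles under rigid motions. Then $Z$ is special Lagrangian in $P=\mathbb C^3$. The link of its asymptotic cone is a flat minimal Legendrian torus, and is therefore unitarily equivalent to the standard one. By Imagi~\cite{Ima}, a special Lagrangian cycle in $\mathbb C^3$ that is asymptotic to the Harvey-Lawson cone with multiplicity one is a translate of the cone, or of one of its smooth Harvey-Lawson deformations. This again gives Definition~\ref{defn:adm}(b).
\end{proof}

\end{document}
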